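\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\medskip{\it Step #1.}}

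\begin{document}
\title{\bf Null controllability for semilinear parabolic equations
up to the critical growth $|y|\ln^2|y|$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the real semilinear heat equation, and its counterpart
with the complex principal part $(1+ib)\pa_t-\Delta$, $b\ne0$, in a bounded
domain of dimension $n\ge2$, with a control acting on an arbitrary open set.
We prove approximate controllability and exact controllability to
trajectories, globally and in any time, for every locally Lipschitz
nonlinearity $f(y)=O(|y|\ln^2|y|)$. No sign condition and no bound on the
growth of $f'$ are required. The exponent $2$ is optimal. For $n\ge2$ this
closes the gap $3/2\le p\le2$ in the logarithmic exponent left open by
Fern\'andez-Cara and Zuazua. We also show that, if the nonlinearity is
multiplied by a bounded function of $(t,x)$, null controllability can fail
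for every $p>3/2$.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. Primary 93B05;
Secondary 35K58, 35Q56, 93C20.

\medskip
\noindent{\bf Key Words}. Null controllability, approximate controllability,
semilinear heat equation, complex principal part, critical growth.

\section{Introduction and main results}\label{s1}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected open set of class
$C^2$, let $\omega\subset\Omega$ be open and non-empty, with characteristic
function $\chi_\omega$, and let $T>0$. We fix $q\in(n+2,\infty)$ and write
\[
Q=(0,T)\times\Omega,\qquad \Sigma=(0,T)\times\pa\Omega,\qquad
a=1+ib,\qquad P=a\pa_t-\Delta .
\]
States and controls take values in a field $\K$, and we treat two cases:
\[
\text{(R)}\quad b=0,\ \K=\R;\qquad\qquad
\text{(C)}\quad b\in\R\setminus\{0\},\ \K=\C .
\]
Let $f:\K\to\K$ be locally Lipschitz and suppose that, for some $C_f>0$,
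\begin{equation}\label{growth}
|f(y)|\le C_f(1+|y|)\ln^2(2+|y|),\qquad y\in\K .
\end{equation}
The control system under study is
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
Py=f(y)+\chi_\omega u&\text{in }Q,\\
y=0&\text{on }\Sigma,\\
y(0)=y_0&\text{in }\Omega .
\end{array}\right.
\end{equation}
It has at most one bounded solution. Without control, solutions may blow up
in an arbitrarily short time. Our main result is the following.

\begin{theorem}\label{main}
Assume (R) or (C), and \eqref{growth}. Let $T>0$ and
$y_0\in L^\infty(\Omega)$.

{\rm(i)} For every $y_1\in C(\overline\Omega)$ vanishing on $\pa\Omega$ and
every $\e_0>0$, there is $u\in L^q(Q)$ such that \eqref{sys} has a bounded
solution with $\|y(T)-y_1\|_{L^\infty(\Omega)}<\e_0$.

{\rm(ii)} Let $y^*$ be a bounded solution of \eqref{sys} for some initial
state and some control in $L^q(Q)$. Then there is $u\in L^q(Q)$ such that
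\eqref{sys} has a bounded solution with $y(T)=y^*(T)$. In particular, if
$f(0)=0$, the system is null controllable in any time.
\end{theorem}

The second result shows that one can neither raise the exponent nor let $f$
depend on $(t,x)$ in an arbitrary way. Put $f_p(y)=|y|\ln^p(1+|y|)$ and
replace the first equation of \eqref{sys} by
\begin{equation}\label{sysc}
Py=c(t,x)f_p(y)+\chi_\omega u .
\end{equation}

\begin{theorem}\label{neg}
Assume (R) or (C), and $\Omega\setminus\overline\omega\ne\emptyset$. For every
$p>3/2$ there is a measurable $c:(0,\infty)\times\Omega\to\K$ with $|c|\le1$
and the following property. For every $T>0$ there is
$y_0\in L^\infty(\Omega)$ such that, whatever the control, \eqref{sysc} has no
weak solution $y\in C([0,T];L^2(\Omega))$ with $y(0)=y_0$ and $y(T)=0$.
If $p>2$, one can take $c\equiv1$.
\end{theorem}

In case (R), Fern\'andez-Cara and Zuazua \cite{FZ} obtained null and
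approximate controllability for $f(y)=o(|y|\ln^{3/2}|y|)$ from the Carleman
estimates of \cite{FI}; see also Barbu \cite{Ba}. They also showed that null
controllability can fail for the growth $|y|\ln^p|y|$ with $p>2$. The last
sentence of Theorem~\ref{neg} is essentially that result, and a dissipative
counterexample is given in \cite{AT}. The range $3/2\le p\le2$ was posed as
an open problem in \cite{FZ}. Le Balc'h \cite{LB} proved, for
$f(y)=o(|y|\ln^2|y|)$ and under sign conditions, that one can reach a state
of constant sign in any time and, under a further integrability condition,
reach zero in large time. Null controllability in small time and the endpoint
$p=2$ are left open there. In case (C), Fu \cite{Fu} proved null
controllability for $f(y)=o(|y|\ln^{1/2}|y|)$, with variable coefficients.
She indicated that the exponent can be raised to $3/2$, and that $3/2$ is
sharp in the sense of \cite{DZZ}.

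The exponent $3/2$ comes from treating $V=f(y)/y$ as a bounded potential, for
which the observability constant is $\exp(C\|V\|_\infty^{2/3})$. Using the
example of Meshkov \cite{Me}, Duyckaerts, Zhang and Zuazua \cite{DZZ} showed
that this constant is optimal for linear systems in even dimensions. Better
constants are known for Lipschitz potentials \cite{ZZ}. Theorem~\ref{neg}
turns the linear obstruction into an actual failure of controllability,
already for a real scalar equation. Hence Theorem~\ref{main} is out of reach
of any argument that uses only the size of $V$.

We proceed differently. Call $h=Py-f(y)$ the source of $y$. It is easy to
approach any target with a source compactly supported in $Q$. We then push
the support of the source into $(0,T)\times\omega$, as poles are pushed in
Runge's theorem. Each step replaces the trajectory, in a thin space-time cap,
by a very large oscillating solution. This solution is a fixed exponential
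composed with an unknown diffeomorphism, so that $f$ enters the equation for
the diffeomorphism only as a given periodic right-hand side. Up to
exponentially small errors, the linearized operator moves tangential
frequencies very little modulo a lattice. Low and high frequencies can
therefore be inverted with two different weights, without the loss inherent
in Carleman estimates.

Several ingredients are classical. Passing through a large auxiliary solution
is the idea of Coron's return method \cite{Co}. We also use a hodograph
transform (cf.\ \cite{KN}), a separate fast variable as in nonlinear geometric
optics \cite{JMR}, norms of Cauchy--Kovalevskaya type, a frequency splitting
in the spirit of \cite{LR}, and an expansion of Combes--Thomas type
\cite{CT}. A related effect of periodicity on unique continuation appears in
\cite{AKS}. Carleman estimates are needed only for the final, local step.

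\begin{remark}\rm
The construction needs a tangential space variable and uses that $P$ has
constant coefficients. It does not cover $n=1$ or the variable coefficients
of \cite{Fu}. Because of a resonance (see \eqref{nonres}), it does not cover
general complex-valued $f$ when $b=0$.
\end{remark}

Section~\ref{s2} contains the change of variables and the linear tools. The
oscillating solution is built in Section~\ref{s3} and glued to a given
function in Section~\ref{s4}. In Section~\ref{s5} we use it to displace the
source. Theorems~\ref{main} and \ref{neg} are proved in Section~\ref{s6}.

\section{A change of variables and partial inverses of $P$}\label{s2}

Throughout, $\nabla$ is the spatial gradient, and $W^{2,1}_q$ is the space of
functions $v$ with $v,\nabla v,\nabla^2v,v_t\in L^q$. We use two standard
facts. First, the Gaussian bound for the Dirichlet heat kernel at complex
times \cite[Section 3.4]{Da} gives, for weak solutions vanishing on $\Sigma$,
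\begin{equation}\label{Linf}
\|v(t)\|_{L^\infty(\Omega)}\le C\big(\|v(0)\|_{L^\infty(\Omega)}
+\|Pv\|_{L^q((0,t)\times\Omega)}\big),\qquad t\le T .
\end{equation}
Second, for bounded cylinders $K\Subset K'$ we have the interior estimate
\begin{equation}\label{int}
\|v\|_{W^{2,1}_q(K)}\le C\big(\|Pv\|_{L^q(K')}+\|v\|_{L^q(K')}\big),
\end{equation}
and $v\mapsto(v,\nabla v)$ is compact from $W^{2,1}_q(K)$ to
$C(\overline K)$ because $q>n+2$; see \cite{LSU}.

A {\it trajectory} with {\it source} $h\in L^q(Q)$ is a bounded weak solution
of $Py=f(y)+h$ in $Q$ vanishing on $\Sigma$. For $g$ in a small closed ball of
$L^q(Q)$ centered at $0$, there is then a trajectory $y^g$ with source $h+g$
and the same initial state, and
\begin{equation}\label{stab}
\|y^g-y^{g'}\|_{L^\infty(Q)}\le C_y\|g-g'\|_{L^q(Q)} .
\end{equation}
To see this, truncate $f$ at the level $\|y\|_\infty+1$ and use \eqref{Linf}
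and Gronwall's lemma.

From here to the end of Section~\ref{s4}, the constants $c,C$ and the
smallness required of the parameter $\e$ depend only on $n,b,q$, unless
otherwise stated. We use the variables $(t,\xi)\in\R^{1+n}$ and put
\[
s=\xi_1,\qquad \eta=(\eta_1,\dots,\eta_n)=(t,\xi_2,\dots,\xi_n),\qquad
S=\{|s|<\Lambda\},\quad \Lambda\ge10 .
\]
Let $\Pi$ be the real part in case (R) and the identity in case (C).

For $k=(\tau,k')\in\R\times\R^{n-1}$ put $\nu(k)=(|k'|^2+ia\tau)^{1/2}$, with
the principal branch, and $r(k)=\Re\nu(k)$. Then
\[
Pe^{\zeta s+ik\cdot\eta}=(\nu(k)^2-\zeta^2)e^{\zeta s+ik\cdot\eta}.
\]
The radicand belongs to $(-\infty,0]$ only if $k=0$. So $\nu$ is continuous,
it is smooth away from $0$, and $r(k)\ge c(|k'|+|\tau|^{1/2})$ by homogeneity.
For $k_*=(\tau_0,1,0,\dots,0)$ we have, uniformly in $m\in\Z\setminus\{0\}$,
\[
r(mk_*)=|m|-\tfrac12b\tau_0\operatorname{sgn}m+O(\tau_0^2).
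\]
Take $\tau_0=0$ in case (R), and $\tau_0>0$ small in case (C). Put
$\nu_1=\nu(k_*)$ and $r_1=r(k_*)$. Then $r_1\le5/4$, $r(mk_*)\ge3/4$ for all
$m\ne0$, and
\begin{equation}\label{nonres}
r(mk_*)\ne r_1\quad\text{for }m\in\mathcal M:=
\begin{cases}\Z\setminus\{1,-1\}&\text{in case (R)},\\
\Z\setminus\{1\}&\text{in case (C)}.\end{cases}
\end{equation}
Our basic solution of $PZ=0$ is
\[
Z=e^{\nu_1s+i\theta},\qquad \theta=k_*\cdot\eta=\xi_2+\tau_0t .
\]

We identify a real vector field $w=(w^1,w^2,0,\dots,0)$ with the complex
function $W=\nu_1w^1+iw^2$. This is a real-linear bijection, and
$w\cdot\nabla Z=WZ$. Put
\[
X(t,\xi)=(t,\xi+w(t,\xi)),\qquad
P_w=a\Big(\pa_t-\sum_lw^l_tD_l\Big)-\sum_lD_l^2,
\]
where $D_l=\sum_m[(I+\nabla w)^{-1}]_{ml}\,\pa_{\xi_m}$ and
$(\nabla w)_{lm}=\pa_{\xi_m}w^l$. Note that $P_w$ commutes with $\Pi$. We call
an expression {\it admissible} if it has the form
\[
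A_0(\nabla W)+A_1(\nabla W)[\nabla^2W,W_t],
\]
where $A_0,A_1$ are power series in $\nabla W,\overline{\nabla W}$ with
constant coefficients, convergent near $0$, and the dependence on the bracket
is real-linear.

\begin{lemma}\label{chain}
Let $w\in W^{2,1}_{q,\rm loc}(S)$ with $\|\nabla w\|_\infty$ small.
Composition with $X$ maps $W^{2,1}_{q,\rm loc}(X(S))$ onto
$W^{2,1}_{q,\rm loc}(S)$, and $(Py)\circ X=P_w(y\circ X)$. We have
$P_w-P=\sum_{1\le|\alpha|\le2}c_\alpha\pa_\xi^\alpha$, where the $c_\alpha$
are admissible and vanish for $W=0$, and those with $|\alpha|=2$ depend only
on $\nabla W$. Moreover,
\begin{equation}\label{ident}
P_wZ=-P(ZW)+Z\,N(W),
\end{equation}
where $N$ is admissible and has no terms of degree less than two.
\end{lemma}

\begin{proof}
For smooth functions the formula for $(Py)\circ X$ is the chain rule. Each
term in the chain rule, for $X$ or for $X^{-1}$, contains at most one second
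derivative or time derivative. The other factors are continuous, and the
Jacobian is bounded above and below. So the general case follows by
mollification. Expanding $P_w$ gives the form of the $c_\alpha$ and shows that
the part of $P_w-P$ linear in $w$ is
\[
-(Pw)\cdot\nabla+2\sum_l\pa_lw\cdot\nabla\pa_l=-[P,w\cdot\nabla].
\]
Since $PZ=0$ and $Z^{-1}\pa^\alpha Z$ is constant, \eqref{ident} follows.
\end{proof}

For $\gamma\in\R$ we define Banach spaces $L_\gamma$ and $H_\gamma$ of
functions on $S$ by
\[
\|F\|_{L_\gamma}=\sup_K\|e^{-\gamma s}F\|_{L^q(K\cap S)},\qquad
\|z\|_{H_\gamma}=\|e^{-\gamma s}(z,\nabla z)\|_{L^\infty(S)}
+\|(\nabla^2z,z_t)\|_{L_\gamma},
\]
where $K$ runs over all translates of the unit cube of $\R^{1+n}$. We say that
$F$ has {\it spectrum in} a closed set $\Xi\subset\R^n$ if
$\varphi(D_\eta)F=0$ for every Fourier multiplier
$\varphi\in C_0^\infty(\R^n\setminus\Xi)$. This property is preserved by
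differentiation and by multiplication by functions of $s$.

\begin{lemma}\label{inv}
Let $\gamma>0$, and let $\Xi\subset\R^n$ be a closed set on which
$r\ne\gamma$. There are $c,C>0$, depending on $\gamma,\Xi$ but not on
$\Lambda$, with the following property. For $|\gamma'-\gamma|\le c$ there is a
linear operator $R:L_{\gamma'}\to H_{\gamma'}$ of norm at most $C$ which
commutes with translations in $\eta$, does not enlarge spectra, and satisfies
$PRF=F$ whenever $F$ has spectrum in $\Xi$.
\end{lemma}

\begin{proof}
The symbol of $e^{-\gamma's}Pe^{\gamma's}$ is the polynomial
$p_{\gamma'}(\sigma,k)=\nu(k)^2-(\gamma'+i\sigma)^2$. Put
$\rho=1+|\tau|^{1/2}+|k'|+|\sigma|$. Then $|p_{\gamma'}|\ge c\rho^2$ for large
$\rho$. The zero set of $p_\gamma$ is thus compact, and $r(k)=\gamma$ on it.
Choose $\psi\in C_0^\infty(\R^{1+n})$ equal to $1$ near this set, with support
disjoint from $\R\times\Xi$. For $\gamma'$ near $\gamma$, the function
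$\mathfrak m=(1-\psi)/p_{\gamma'}$ is smooth and
\[
|\pa_\tau^l\pa_{\sigma,k'}^\alpha\mathfrak m|
\le C_{l,\alpha}\,\rho^{-2-2l-|\alpha|}.
\]
By parabolic scaling, the piece of $\mathfrak m$ where $\rho\sim2^l$ has a
kernel of $L^1$ norm $O(4^{-l})$. Hence $\mathfrak m(D)$ is a convolution with
a kernel bounded in $L^1$. Extend $F$ by zero and put
$RF=e^{\gamma's}\mathfrak m(D)(e^{-\gamma's}F)$. Then
\[
PRF=F-e^{\gamma's}\psi(D)(e^{-\gamma's}F)\quad\text{in }\R^{1+n},
\]
and the last term vanishes if $F$ has spectrum in $\Xi$. By Minkowski's
inequality, $e^{-\gamma's}RF$ and $e^{-\gamma's}PRF$ have $L^q$ norm at most
$C\|F\|_{L_{\gamma'}}$ on every unit cube of $\R^{1+n}$. The bound in
$H_{\gamma'}$ now follows from \eqref{int}.
\end{proof}

\section{An oscillating solution with curved level sets}\label{s3}

Let $0<\e<1$ and $0<\kappa_l\le\e/\Lambda$ for $l=1,\dots,n$. For $j\in\Z^n$
put $|j|=\sum|j_l|$, and define
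\[
\phi(\eta)=\sum_{l=1}^n(1-\cos\kappa_l\eta_l),\qquad
k^j=(j_1\kappa_1,\dots,j_n\kappa_n),\qquad\text{so that }\
|k^j|\le\e|j|/\Lambda .
\]
A function on $S$ is {\it of type $j$} if it equals $e^{ik^j\cdot\eta}$ times
a function of $(s,\theta)$ that is $2\pi$-periodic in $\theta$. Equivalently,
translation by any $\eta^0$ with $k_*\cdot\eta^0\in2\pi\Z$ multiplies it by
$e^{ik^j\cdot\eta^0}$. Thus the operators of Lemma~\ref{inv} preserve types.

By \eqref{nonres}, $r\ne r_1$ on a closed uniform neighborhood $\Xi_0$ of
$\mathcal Mk_*$. Fix $c_0\in(0,1/2)$ smaller than the radius of this
neighborhood and smaller than the constant $c$ of Lemma~\ref{inv} for
$(r_1,\Xi_0)$. Put $\beta=1+4/c_0$. For sequences $F=(F_j)_{j\in\Z^n}$, with
$F_j$ of type $j$, we introduce the norms
\begin{gather*}
\|F\|_{\cA}=\sum_j\|e^{(\beta-s/\Lambda)|j|}F_j\|_{L_0},\qquad
\|F\|_{\cA^\infty}=\sum_j\|e^{(\beta-s/\Lambda)|j|}F_j\|_{L^\infty(S)},\\
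\|W\|_{\cX}=\Lambda^{-1}\|W\|_{\cA^\infty}+\|\nabla W\|_{\cA^\infty}
+\|(\nabla^2W,W_t)\|_{\cA}.
\end{gather*}
Sequences are multiplied by convolution in $j$ and conjugated by
$(\overline F)_j=\overline{F_{-j}}$. Both operations commute with summation,
and we also write $F$ for the function $\sum F_j$. Since
$\beta-s/\Lambda\ge4/c_0>0$ on $S$, the space $\cA^\infty\subset\cA$ is a
Banach algebra, $\|FF'\|_{\cA}\le\|F\|_{\cA^\infty}\|F'\|_{\cA}$, and
\begin{equation}\label{tail}
\sum_je^{4|j|/c_0}\|F_j\|_{L_0}\le\|F\|_{\cA},\qquad
\sum_je^{4|j|/c_0}\|F_j\|_{L^\infty}\le\|F\|_{\cA^\infty}.
\end{equation}
In particular, an admissible expression defines an analytic $\cA$-valued map
of $\nabla W\in\cA^\infty$ and $(\nabla^2W,W_t)\in\cA$ near $0$, with bounds
independent of $\Lambda$ and the $\kappa_l$. Put
\[
\cL W=Z^{-1}P(ZW)=PW-2\nu_1\pa_sW-2i\pa_{\xi_2}W .
\]

\begin{lemma}\label{CK}
For small $\e$ there is a real-linear operator $\cR:\cA\to\cX$ of norm at
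most $C$ such that
$\Pi(Z\cL\cR F)=\Pi\big(Z\sum_{|j|\le c_0\Lambda}F_j\big)$.
\end{lemma}

\begin{proof}
We treat each $F_j$ with $|j|\le c_0\Lambda$ separately and discard the
others. Put $\gamma=|j|/\Lambda\le c_0$. The $m$-th Fourier mode of $F_j$ in
$\theta$, denoted by $F_j^m$, is an average of translates of $F_j$ with
unimodular factors. So $\|F_j^m\|_{L_\gamma}\le\|F_j\|_{L_\gamma}$.

\step1 Let $F_j'=F_j-F_j^0$ in case (C), and $F_j'=F_j-F_j^0-F_j^{-2}$ in
case (R). Then $ZF_j'\in L_{r_1+\gamma}$ has spectrum in
$k^j+\mathcal Mk_*\subset\Xi_0$. By Lemma~\ref{inv}, $W=Z^{-1}R(ZF_j')$ is of
type $j$, solves $\cL W=F_j'$, and satisfies
$\|W\|_{H_\gamma}\le C\|F_j\|_{L_\gamma}$.

\step2 Write $F_j^0=e^{ik^j\cdot\eta}g(s)$ and look for
$W=e^{ik^j\cdot\eta}v(s)$. The equation $\cL W=F_j^0$ reads
\[
(\pa_s+\alpha')(\pa_s-\alpha)v=-g,\qquad
\alpha=\nu(k_*+k^j)-\nu_1,\quad \alpha'=\nu(k_*+k^j)+\nu_1 .
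\]
Here $\Re\alpha'\ge3/4$ and $|\alpha|\le C|k^j|\le C\e\gamma\le\gamma/2$. Take
\[
v_1(s)=-\int_{-\Lambda}^se^{-\alpha'(s-s')}g(s')\,ds',\qquad
v(s)=\int_{-\Lambda}^se^{\alpha(s-s')}v_1(s')\,ds' .
\]
Then
\[
|v_1|\le Ce^{\gamma s}\|F_j\|_{L_\gamma},\qquad
|v|\le C\min(\Lambda,\gamma^{-1})\,e^{\gamma s}\|F_j\|_{L_\gamma}.
\]
We have $v'=v_1+\alpha v$ and $v''=-g-\alpha'v_1+\alpha v'$. In every
derivative of $W$, the function $v$ itself therefore appears with a factor
$\alpha$ or a component of $k^j$, and both are at most $\gamma$ in modulus.
Consequently
\[
\|e^{-\gamma s}(\Lambda^{-1}W,\nabla W)\|_{L^\infty}
+\|(\nabla^2W,W_t)\|_{L_\gamma}\le C\|F_j\|_{L_\gamma}.
\]

\step3 In case (R) there remains
$F_j^{-2}=e^{ik^j\cdot\eta-2i\theta}g(s)$. Since $Z=e^{s+i\theta}$,
\[
\Re(ZF_j^{-2})=\Re\big(Ze^{-ik^j\cdot\eta}\,\overline{g(s)}\big).
\]
So we apply Step 2 to $e^{-ik^j\cdot\eta}\overline g$, which is of type $-j$.
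Multiplying all these estimates by $e^{\beta|j|}$ and summing proves the lemma.
\end{proof}

\begin{theorem}\label{profile}
Let $\e$ be small, and let $G$ be of type $0$ with $|G|\le\e$. There is
$W^0\in\cX$ such that
\begin{gather}
\|W^0-\nu_1\Lambda\phi\|_{\cX}+\|\nabla W^0\|_{\cA^\infty}
+\|(\nabla^2W^0,W^0_t)\|_{\cA}\le C\e,\label{W0}\\
\|P_{w^0}(\Pi Z)-\Pi(ZG)\|_{L_0}\le e^{-2\Lambda}.\label{res}
\end{gather}
\end{theorem}

\begin{proof}
The function $W^*=\nu_1\Lambda\phi$ has only components with $|j|\le1$, and
$\nabla W^*$, $\nabla^2W^*$, $W^*_t$ are $O(\e)$ in $\cA^\infty$. Hence
$\|\cL W^*\|_{\cA}+\|G\|_{\cA}\le C_1\e$. On the ball of radius $2C_1\e$ in
$\cA$, the map $F\mapsto N(W^*+\cR F)$ has size $O(\e^2)$ and Lipschitz
constant $O(\e)$. So this ball contains a solution of
\[
F=-\cL W^*+N(W^*+\cR F)-G .
\]
Put $W^0=W^*+\cR F$. Then \eqref{W0} holds, and \eqref{ident} gives
$P_{w^0}Z=Z(G+F-\cL\cR F)$. By Lemma~\ref{CK},
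\[
P_{w^0}(\Pi Z)-\Pi(ZG)=\Pi\Big(Z\sum_{|j|>c_0\Lambda}F_j\Big).
\]
By \eqref{tail}, the $L_0$ norm of the right side is at most
$2C_1\e\,e^{5\Lambda/4-4\Lambda}$.
\end{proof}

\section{Gluing the oscillating solution to a given function}\label{s4}

Fix a smooth function $\chi_+(s)$, equal to $0$ for $s\le-1$ and to $1$ for
$s\ge0$. Put $\chi_-=1-\chi_+$ and $\chi_0(s)=\chi_-(s+1)$. Thus $\chi_0=1$
for $s\le-2$ and $\chi_0=0$ for $s\ge-1$.

Let $W^0$ satisfy \eqref{W0} and let $M\ge1$. We perturb $\Pi(MZ)$ by a
$\K$-valued function $z$. For $s\le-1$ we add $z$ to it, and for $s\ge0$ we
change the diffeomorphism instead. Precisely, put
\[
W'=-\frac{\chi_+z}{MZ},\qquad W[z]=W^0+W' ,
\]
and let $w[z]$ be the corresponding vector field. By \eqref{ident},
\begin{equation}\label{expand}
P_{w[z]}\big(\Pi(MZ)+\chi_-z\big)=P_{w^0}\Pi(MZ)+Pz+\cV z+\cQ(z),
\end{equation}
where, $N'$ being the real differential of $N$,
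\begin{align*}
\cV z&=(P_{w^0}-P)(\chi_-z)-\Pi\big(Z\,N'(W^0)[\chi_+z/Z]\big),\\
\cQ(z)&=(P_{w[z]}-P_{w^0})(\chi_-z)
+\Pi\big(MZ\{N(W^0+W')-N(W^0)-N'(W^0)[W']\}\big).
\end{align*}

Put $\langle k\rangle=\operatorname{dist}(k,\Z k_*)$ and $\gamma_2=1/4$. The
compact set $\{r=\gamma_2\}$ does not meet $\Z k_*$. So we can fix
$\mu\in(0,1/8)$, and then $\gamma_1\in(0,1/4)$, such that
\[
r\ne\gamma_2\ \text{ on }\ \Xi_2=\{\langle k\rangle\le4\mu\},\qquad
r>\gamma_1\ \text{ on }\ \Xi_1=\{\langle k\rangle\ge\mu\}.
\]
Let $\cF=L_{\gamma_1}\cap L_{\gamma_2}$, with the sum of the two norms. Let
$\cH$ be defined like $H_\gamma$, with $e^{\gamma s}$ replaced by
$\max(e^{\gamma_1s},e^{\gamma_2s})$. The next lemma is the key linear
estimate. Its point is that the bound does not depend on $\Lambda$.

\begin{lemma}\label{key}
For small $\e$ and large $\Lambda$ there is a real-linear operator
$\cG:\cF\to\cH$ on $\K$-valued functions, of norm at most $C$, such that
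$(P+\cV)\cG=I$.
\end{lemma}

\begin{proof}
In case (R), $\cV$ has real coefficients. We extend it complex-linearly and
take real parts at the end. So we may work with complex-valued functions.

\step1 The function $\cV z$ is a linear combination of
$z,\nabla z,\nabla^2z,z_t$ and, in case (C), of their conjugates. By
Lemma~\ref{chain} and \eqref{W0}, all its coefficients are $O(\e)$ in $\cA$,
and those of the second derivatives and time derivatives are $O(\e)$ in
$\cA^\infty$. Here we use that $Z/\overline Z$ and the derivatives of
$\chi_\pm$ are bounded and of type $0$. Let $\cV_j$ be the operator formed
with the $j$-th components of the coefficients. By \eqref{tail}, for every
$\gamma$,
\begin{equation}\label{Vj}
\cV=\sum_j\cV_j,\qquad
\sum_je^{4|j|/c_0}\|\cV_j\|_{H_\gamma\to L_\gamma}\le C\e .
\end{equation}
Multiplication by a function of type $j$ translates spectra by elements of
$k^j+\Z k_*$, as one sees by taking Fej\'er means in $\theta$. Conjugation
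replaces $k$ by $-k$. So if $z$ has spectrum in
$\{d_1\le\langle k\rangle\le d_2\}$, where $0\le d_1\le d_2\le\infty$, then
\begin{equation}\label{shift}
\cV_jz\ \text{ has spectrum in }\
\{d_1-\e|j|/\Lambda\le\langle k\rangle\le d_2+\e|j|/\Lambda\}.
\end{equation}

\step2 Take $\varphi_0\in C_0^\infty(\{|k|<3\mu\})$ equal to $1$ for
$|k|\le2\mu$, and put $\varphi(k)=\sum_m\varphi_0(k-mk_*)$. By Poisson's
formula, $\varphi(D_\eta)$ is the convolution with the finite measure
$2\pi\check\varphi_0(\eta)\sum_{l\in\Z}\delta(k_*\cdot\eta-2\pi l)$, where
$\check\varphi_0$ is the inverse Fourier transform. Hence it is bounded on
each $L_\gamma$. Given $F\in\cF$, put
\[
F^{(2)}=\varphi(D_\eta)F,\qquad F^{(1)}=F-F^{(2)} .
\]
These have spectrum in $\{\langle k\rangle\le3\mu\}$ and
$\{\langle k\rangle\ge2\mu\}$, respectively.

\step3 For $\iota=1,2$, let $R_\iota:L_{\gamma_\iota}\to H_{\gamma_\iota}$ be
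given by Lemma~\ref{inv} for $(\gamma_\iota,\Xi_\iota)$. By \eqref{Vj}, for
small $\e$ the series
\[
U_\iota=\sum_{l\ge0}(-\cV R_\iota)^lF^{(\iota)}
=\sum_{l\ge0}\ \sum_{j^1,\dots,j^l\in\Z^n}
(-\cV_{j^1}R_\iota)\cdots(-\cV_{j^l}R_\iota)F^{(\iota)}
\]
converges absolutely in $L_{\gamma_\iota}$, its norm is at most
$C\|F\|_{\cF}$, and
\[
(P+\cV)R_\iota U_\iota=F^{(\iota)}+(PR_\iota-I)U_\iota .
\]
Assume $\e c_0\le\mu$. By \eqref{shift}, each term with
$|j^1|+\dots+|j^l|\le c_0\Lambda$ has spectrum in $\Xi_\iota$, and so it is
annihilated by $PR_\iota-I$. By \eqref{Vj}, the norms of the other terms add
up to at most $Ce^{-4\Lambda}\|F\|_{\cF}$. Now $PR_\iota-I$ is bounded on
$L_{\gamma_\iota}$, and since $|s|<\Lambda$,
\begin{equation}\label{compare}
\|\cdot\|_{\cF}\le2e^{\Lambda/4}\|\cdot\|_{L_\gamma},
\qquad 0\le\gamma\le1/4 .
\end{equation}
Thus $\cG_0F=R_1U_1+R_2U_2$ satisfies $\|\cG_0F\|_{\cH}\le C\|F\|_{\cF}$ and
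$(P+\cV)\cG_0=I+\mathcal E$, where
$\|\mathcal E\|_{\cF\to\cF}\le Ce^{-3\Lambda}$. We take
$\cG=\cG_0(I+\mathcal E)^{-1}$.
\end{proof}

We now bring in the nonlinearity. Let $\delta>0$ satisfy
\begin{equation}\label{delta}
8C_f\delta^2\le\e,
\end{equation}
and for a large parameter $\lambda$ put $\Lambda=\delta\lambda$ and
$f^\lambda=\lambda^{-2}f$. We write
$\|v\|_*=\|(v,\nabla v)\|_{L^\infty(S)}$.

\begin{theorem}\label{glue}
Let $\e$ be small and assume \eqref{growth} and \eqref{delta}. For every
$A\ge1$ there is $M\ge1$ such that, for all large $\lambda$ and all
$\kappa_l\in(0,\e/\Lambda]$, one can find $W^0$ satisfying \eqref{W0} with the
following property. For each $\K$-valued $v\in W^{2,1}_{q,\rm loc}(S)$ with
$\|v\|_*\le A$ there is a $\K$-valued $z$ with $\|z\|_{\cH}\le CA$ such that
\[
Y=\Pi(MZ)+\chi_-z+\chi_0v
\]
satisfies
\begin{equation}\label{Yeq}
P_{w[z]}Y-f^\lambda(Y)=\chi_0\big(P_{w^0}v-f^\lambda(Y)\big)
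\quad\text{in }S .
\end{equation}
The map $v\mapsto z$ is Lipschitz from $\|\cdot\|_*$ to $\cH$, and
\begin{equation}\label{wz}
|\nabla w[z]|\le1/10,\qquad
|w[z]-(\Lambda\phi,0,\dots,0)|\le\Lambda/200 .
\end{equation}
\end{theorem}

\begin{proof}
The number $M$ will be chosen in Step 3, independently of $\lambda$.

\step1 The function $G=\one_{\{s>0\}}f^\lambda(\Pi(MZ))/(MZ)$ is of type $0$,
because $f$ does not depend on $(t,x)$. For $0<s<\Lambda$ we have
$1\le M|Z|\le Me^{5\Lambda/4}$. So, for large $\lambda$,
\[
|G|\le2C_f\lambda^{-2}\ln^2(2+Me^{5\Lambda/4})\le8C_f\delta^2\le\e .
\]
This is the only use of \eqref{growth}. Theorem~\ref{profile} and
\eqref{compare} give $W^0$ with
\[
P_{w^0}\Pi(MZ)=\one_{\{s>0\}}f^\lambda(\Pi(MZ))+\varrho,\qquad
\|\varrho\|_{\cF}\le2Me^{-\Lambda}.
\]
We have $Y=\Pi(MZ)$ for $s>0$, and $w[z]=w^0$ for $s\le-1$. Hence, by
\eqref{expand}, equation \eqref{Yeq} is equivalent to
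\begin{equation}\label{zeq}
(P+\cV)z=-[P_{w^0},\chi_0]v-\varrho-\cQ(z)
+(\one_{\{s\le0\}}-\chi_0)f^\lambda(Y).
\end{equation}

\step2 The commutator is a first order operator supported in $-2\le s\le-1$,
with coefficients bounded in $L_0$. So
$\|[P_{w^0},\chi_0]v\|_{\cF}\le C\|v\|_*$.

The last term of \eqref{zeq} is supported in $-2\le s\le0$, where
$|Y|\le C(M+\|z\|_{\cH}+A)$. For fixed $M$ and bounded $z$, its norm in $\cF$
and its Lipschitz constant with respect to $(z,v)$ are $O(\lambda^{-2})$.

The functions $W'$ and $\cQ(z)$ vanish for $s\le-1$. On a unit cube $K$
centered at height $s\ge-2$,
\begin{equation}\label{Wp}
\|(W',\nabla W')\|_{L^\infty(K\cap S)}+\|(\nabla^2W',W'_t)\|_{L^q(K\cap S)}
\le CM^{-1}e^{(1/4-r_1)s}\|z\|_{\cH}.
\end{equation}
Admissible expressions are affine in $(\nabla^2W,W_t)$, and
$|MZ|=Me^{r_1s}$. Thus, for $\|z\|_{\cH},\|\tilde z\|_{\cH}\le cM$, Taylor's
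formula gives
\[
\|\cQ(z)-\cQ(\tilde z)\|_{L^q(K\cap S)}\le CM^{-1}e^{(1/2-r_1)s}
(\|z\|_{\cH}+\|\tilde z\|_{\cH})\|z-\tilde z\|_{\cH}.
\]
Since $r_1\ge3/4$, we conclude that
\[
\cQ(0)=0,\qquad \|\cQ(z)-\cQ(\tilde z)\|_{\cF}\le
CM^{-1}(\|z\|_{\cH}+\|\tilde z\|_{\cH})\|z-\tilde z\|_{\cH}.
\]

\step3 Consider the map sending $z$ to $\cG$ applied to the right side of
\eqref{zeq}. Choose $C_1$ large, then $M$ large compared with $C_1A/\e$, and
then $\lambda$ large. By Step 2, this map sends the ball
$\|z\|_{\cH}\le C_1A$ into itself with Lipschitz constant at most $1/2$, and
it is Lipschitz in $v$. Its fixed point solves \eqref{zeq}. By \eqref{Wp},
$|W'|+|\nabla W'|\le\e$. Together with \eqref{W0}, this gives \eqref{wz} for
small $\e$.
\end{proof}

\section{Displacement of the source}\label{s5}

From now on $\e=\e(n,b,q)$ is fixed as in Theorem~\ref{glue}. Choose any
Cartesian coordinates $x=(x_1,x')$ in $\R^n$, with any origin; this does not
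change $P$. For $t_0\in(0,T)$, $T_1>0$ and $\delta$ satisfying \eqref{delta},
put
\begin{align*}
\cB&=\{|t-t_0|<T_1,\ |x_1|<\delta,\ |x_l|<\pi\delta/\e\text{ for }l\ge2\},\\
\Phi(t,x')&=1-\cos\frac{\pi(t-t_0)}{T_1}
+\sum_{l=2}^n\Big(1-\cos\frac{\e x_l}{\delta}\Big),\\
\cC&=\cB\cap\{\delta/10<x_1<\delta/3,\ \Phi<1/20\},\qquad
\cB^+=\overline\cB\cap\{x_1\ge\delta/3\}.
\end{align*}
We can remove the source from $\cC$ at the price of a new source in $\cB^+$.

\begin{theorem}\label{cap}
Suppose $\overline\cB\subset Q$. Let $y$ be a trajectory with source $h$, and
let $\e_1>0$. There is a trajectory $\tilde y$, with source $\tilde h$, such
that $\tilde y(0)=y(0)$, $\|\tilde y(T)-y(T)\|_{L^\infty(\Omega)}<\e_1$ and
\[
\supp\tilde h\subset(\supp h\setminus\cC)\cup\cB^+ .
\]
\end{theorem}

\begin{proof}
In this proof, constants may depend on $y,f,\cB$, but not on $\lambda$ or
$g$. Let $\mathcal D$ be the ball of $L^q(Q)$ on which \eqref{stab} holds.

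\step1 Take $\kappa_1=\pi/(\lambda^2T_1)$ and $\kappa_l=\e/\Lambda$ for
$l\ge2$. Then $\kappa_1\le\e/\Lambda$ for large $\lambda$. Extend a field $w$
satisfying \eqref{wz} to $\R^{1+n}$ continuously, as a function independent of
$s$ on each side of $S$. Put
\[
\Psi_w(t,\xi)=\big(t_0+\lambda^{-2}t,\ \lambda^{-1}(\xi+w(t,\xi))\big).
\]
Since $w$ is $\frac1{10}$-Lipschitz in $\xi$, this is a homeomorphism of
$\R^{1+n}$.

Fix $\zeta_0\in C_0^\infty(Q)$ equal to $1$ near $\overline\cB$. By
\eqref{stab} and \eqref{int}, the map
$g\mapsto(\zeta_0y^g,\nabla(\zeta_0y^g))$ is continuous on $\mathcal D$, with
relatively compact range in $L^\infty$. So there is $A$ such that
$\|(\zeta_0y^g)\circ\Psi_w\|_*\le A$ for all $g\in\mathcal D$, $\lambda\ge1$
and $w$ as above. Apply Theorem~\ref{glue} with this $A$ to
\[
v=(\zeta_0y^g)\circ\Psi_{w^0},
\]
and let $z,Y$ be the resulting functions. We regard $s$ as a function of
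$(t,x)$ through $\Psi_{w[z]}^{-1}$. The set $\{s\le-1\}$, and the map
$\Psi_{w[z]}^{-1}$ on it, do not depend on $g$. By \eqref{wz},
\begin{equation}\label{level}
\big|s/\Lambda-x_1/\delta+\Phi(t,x')\big|\le1/100 .
\end{equation}
Put $y^\sharp=Y\circ\Psi_{w[z]}^{-1}$ in $\cB\cap\{|s|<\Lambda\}$. By
Lemma~\ref{chain}, $y^\sharp$ and $s$ are locally in $W^{2,1}_q$ on this set,
and \eqref{Yeq} becomes
\begin{equation}\label{sharp}
Py^\sharp-f(y^\sharp)=\chi_0(s)\big(Py^g-f(y^\sharp)\big).
\end{equation}
For $s\le-1$ we have $Y-v=\Pi(MZ)+z+(\chi_0-1)v$, and therefore
\begin{equation}\label{decay}
|y^\sharp-y^g|+\lambda^{-1}|\nabla(y^\sharp-y^g)|\le Ce^{\gamma_1s}
\quad\text{in }\cB\cap\{-\Lambda<s\le-1\}.
\end{equation}

\step2 Choose smooth functions $\zeta_1,\zeta_2:\R\to[0,1]$ with $\zeta_1=1$
on $(-\infty,1/3]$, $\zeta_1=0$ on $[1/2,\infty)$, $\zeta_2=0$ on
$(-\infty,-1/2]$ and $\zeta_2=1$ on $[-1/4,\infty)$. Put
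$\zeta=\zeta_1(x_1/\delta)\zeta_2(s/\Lambda)$ in $\cB$, and $\zeta=0$ outside
$\cB$. By \eqref{level}, wherever $\zeta\ne0$ we have
\[
\Phi\le1.01,\qquad |x_1|\le0.51\,\delta,\qquad |s|\le0.51\,\Lambda .
\]
On the faces of $\cB$ other than $x_1=\pm\delta$ we have $\Phi\ge2$. Hence
$\zeta$ has compact support in $\cB\cap\{|s|<\Lambda\}$, and
\[
\tilde y=y^g+\zeta(y^\sharp-y^g)
\]
is a trajectory which equals $y^g$ outside $\cB$. Let $\tilde h$ be its
source. The set $U=\cB\cap\{x_1<\delta/3,\ -\Lambda/2<s<-1\}$ does not depend
on $g$. Define
\[
\Gamma(g)=\one_U\big\{f(\tilde y)-f(y^g)-[P,\zeta](y^\sharp-y^g)\big\}.
\]
We claim that
\begin{equation}\label{newh}
\tilde h=\chi_0(s)\big(h+g-\Gamma(g)\big)
\quad\text{a.e. in }\cB\cap\{x_1<\delta/3\}.
\end{equation}
Indeed, for $s<-\Lambda/2$ we have $\tilde y=y^g$. For $-\Lambda/2<s<-2$,
\eqref{sharp} gives $Py^\sharp=Py^g$, so that
$P\tilde y=Py^g+[P,\zeta](y^\sharp-y^g)$. For $s>-\Lambda/4$ we have $\zeta=1$
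and $\tilde y=y^\sharp$, and \eqref{newh} is the same as \eqref{sharp}.

\step3 The Jacobian of $\Psi_{w^0}$ is at most $C\lambda^{-n-2}$, and on
$\Psi_{w^0}^{-1}(U)$ the variable $\eta$ stays in a box of volume
$C\lambda^{n+1}$. Hence
\[
\int_Ue^{q\gamma_1s}\,dtdx\le C\lambda^{-1}.
\]
The same change of variables, with Lemma~\ref{chain} and \eqref{W0}, gives
$\|P\zeta\|_{L^q(U)}\le C\lambda^2$ and $|\nabla\zeta|\le C\lambda$ in $U$. In
$U$, the commutator $[P,\zeta]=(P\zeta)-2\nabla\zeta\cdot\nabla$ is supported
in $s\le-\Lambda/4$. Since $f$ is locally Lipschitz, \eqref{decay} yields
\begin{equation}\label{small}
\|\Gamma(g)\|_{L^q(Q)}\le
C\big(\lambda^{-1/q}+\lambda^2e^{-\gamma_1\delta\lambda/4}\big),
\qquad g\in\mathcal D .
\end{equation}
So $\Gamma$ maps $\mathcal D$ into itself for large $\lambda$. For fixed
$\lambda$, Theorem~\ref{glue} shows that $\Gamma(g)$ is a Lipschitz function
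of $v$ for the norm $\|\cdot\|_*$. By Step 1, $\Gamma$ is thus continuous and
compact, and Schauder's theorem gives $g=\Gamma(g)$.

This $g$ vanishes outside $\cB$. Therefore $\tilde h=h$ outside $\cB$, and
$\tilde h=\chi_0(s)h$ in $\cB\setminus\cB^+$ by \eqref{newh}. By
\eqref{level}, $s>0$ in $\cC$, so $\tilde h=0$ there. Finally,
$\tilde y(T)=y^g(T)$ tends uniformly to $y(T)$ as $\lambda\to\infty$, by
\eqref{stab} and \eqref{small}.
\end{proof}

\section{Proof of the main results}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)}]
Fix $y_0,y_1,\e_0$. Call a compact set $K\subset\Omega$ {\it sufficient} if
some trajectory with $y(0)=y_0$ and $\|y(T)-y_1\|_\infty<\e_0$ has its source
supported in $I\times K$, for a compact interval $I\subset(0,T)$. We must find
a sufficient subset of $\omega$.

\step1 Choose $y_2\in C_0^\infty(\Omega)$ with $\|y_2-y_1\|_\infty<\e_0$. The
function $(1-t/T)e^{t\Delta/a}y_0+(t/T)y_2$ is a trajectory with bounded
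source. By \eqref{stab}, we may cut this source off outside a large compact
subset of $Q$. So a sufficient set exists.

\step2 We claim that if $K$ is compact and $K\cup\overline B(x^0,R)$ is
sufficient, then so is $K\cup\overline B(x^0,R')$ for every $R'\in(0,R)$.
Suppose, on the contrary, that the infimum $R_*$ of the sufficient radii is
positive. For each $x^*$ with $|x^*-x^0|=R_*$, choose coordinates in which
\[
x^*=(\delta/5,0,\dots,0),\qquad x^0=(\delta/5+R_*,0,\dots,0).
\]
Fix $\delta<R_*$ so small that \eqref{delta} holds, that the spatial
projections of all the boxes $\overline\cB$ lie in $\Omega$, and that
\[
R_0^2:=(R_*-2\delta/15)^2+n(\pi\delta/\e)^2<R_*^2 .
\]
Whatever $t_0$ and $T_1$, we have $|x-x^0|\le R_0$ on $\cB^+$, and $\cC$
contains $\{|t-t_0|<T_1/20\}\times B(x^*,\delta/20)$. Choose $R_\pm$ with
$R_0<R_-<R_*<R_+$ and $R_+-R_-<\delta/20$.

The set $K\cup\overline B(x^0,R_+)$ is sufficient. Take a corresponding
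trajectory and interval $I$, and let $0<T_1<\operatorname{dist}(I,\{0,T\})$.
Finitely many sets $\cC$ with $t_0\in I$ cover
$I\times\{R_-\le|x-x^0|\le R_+\}$. Apply Theorem~\ref{cap} to each of them in
turn, with $\e_1$ so small that the strict inequality
$\|y(T)-y_1\|_\infty<\e_0$ persists. The last trajectory shows that
$K\cup\overline B(x^0,R_-)$ is sufficient, which is a contradiction.

\step3 By Step 1, a finite union of closed balls in $\Omega$ is sufficient.
Let $x^0$ be the center of one of them. Since $\Omega$ is connected, there are
$R>0$ and points $x^1,\dots,x^m$ with $x^m\in\omega$, $|x^{l+1}-x^l|<R/2$ and
$\overline B(x^l,R)\subset\Omega$. By Step 2, we may replace our ball by
$\overline B(x^0,R/2)$, then by the larger ball $\overline B(x^1,R)$, then by
$\overline B(x^1,R/2)$, and so on. We end with a small ball in $\omega$. Doing
this for each ball completes the proof.
\end{proof}

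\begin{proof}[Proof of Theorem \ref{main}\,{\rm(ii)}]
The function $y^*(T/2)$ is continuous on $\overline\Omega$ and vanishes on
$\pa\Omega$. By (i), we can make $v_0=y(T/2)-y^*(T/2)$ as small as we wish in
$L^\infty$. It remains to prove local controllability. We recall the standard
argument, renaming the remaining time interval $(0,T)$.

\step1 Fix a non-empty open set $\omega_0\Subset\omega$ and $L>0$. We use the
following dual form of the observability estimates of \cite{FI} in case (R)
and \cite[Theorem 1.1]{Fu} in case (C). On any time interval, if
$\|V\|_\infty\le L$, the Dirichlet problem for $Pv=Vv+\chi_{\omega_0}u$ can be
steered from any $v_0\in L^2(\Omega)$ to $0$ with
$\|u\|_{L^2}\le C\|v_0\|_{L^2}$, where $C$ is independent of $V$ and $v_0$.

Let $v^1$ be such a controlled solution, with control acting only for $t>T/2$,
and let $v^2$ be the uncontrolled solution. Take $\chi\in C_0^\infty(\omega)$
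equal to $1$ near $\overline{\omega_0}$, and a smooth $\vartheta(t)$ with
$\vartheta=1$ on $[0,T/2]$ and $\vartheta(T)=0$. Then
$v=(1-\chi)v^1+\chi\vartheta v^2$ goes from $v_0$ to $0$, with the control
\[
u=a\chi\vartheta'v^2+[P,\chi](\vartheta v^2-v^1).
\]
The last term vanishes for $t\le T/2$ and near $\overline{\omega_0}$. By
interior regularity, \eqref{Linf} and Gronwall's lemma,
\begin{equation}\label{loc}
\|u\|_{L^q(Q)}+\|v\|_{L^\infty(Q)}\le C_L\|v_0\|_{L^\infty(\Omega)} .
\end{equation}

\step2 Let $L$ be a Lipschitz constant of $f$ on
$\{|y|\le\|y^*\|_\infty+1\}$, and suppose $C_L\|v_0\|_\infty\le1$. For
$\sigma>0$ and $\|\tilde v\|_{L^\infty(Q)}\le1$ put
\[
V_\sigma[\tilde v]=\big(f(y^*+\tilde v)-f(y^*)\big)\,
\overline{\tilde v}\,/(|\tilde v|^2+\sigma).
\]
Assign to $\tilde v$ the set of solutions of
$Pv=V_\sigma[\tilde v]v+\chi_\omega u$ that go from $v_0$ to $0$ and satisfy
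\eqref{loc}. These sets are non-empty and convex. By the energy estimate they
lie in a fixed compact subset of $L^2(Q)$, and the graph of the assignment is
closed in $L^2(Q)\times L^2(Q)$. Kakutani's theorem gives a fixed point $v$.
Since $|V_\sigma[v]v-f(y^*+v)+f(y^*)|\le L\sqrt\sigma$, we may let
$\sigma\to0$ along a subsequence. In the limit, $y=y^*+v$ is the required
solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
We use the test function method of \cite{FZ}, with an oscillating test
function inspired by \cite{Me}. Apart from $\Pi$, the notation of
Sections~\ref{s2}--\ref{s5} is no longer in force. Let $B=B(0,R)$ with
$\overline B\subset\Omega\setminus\overline\omega$. Put $d=1-|x|^2/R^2$, and
fix $N$ with $3N/2+2<pN$. For a large parameter $K$, define in $B$
\[
\ell=Kd^{-N},\qquad \rho=K^{-1/2}d^{1+N/2},\qquad
\lambda=\big((1+b^2)|\nabla\ell|^2+K^{3/2}\big)^{1/2}.
\]
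With constants independent of $K$,
\begin{equation}\label{scales}
|\nabla^2\ell|+|\nabla\lambda|\le C\rho^{-2},\qquad
|\nabla\rho|\le CK^{-1/2},\qquad (\lambda\rho)^{-1}\le CK^{-1/4}.
\end{equation}

\step1 For large $K$, take a Whitney covering of $B$ by balls
$B_j=B(x^j,\rho(x^j))\subset B$, each meeting fewer than $m=m(n)$ others. Let
$\chi_j\ge0$ be a subordinate partition of unity with
$|\nabla^l\chi_j|\le C_l\rho^{-l}$. Put $g_j=\nabla\ell(x^j)$ and
$\lambda_j=\lambda(x^j)$. By \eqref{scales}, $\lambda$ is comparable to
$\lambda_j$ on $B_j$. Choose successively $k_j\in\R^n$ and $\tau_j\in\R$ with
\[
|k_j+bg_j|=\lambda_j,\qquad \tau_j=2g_j\cdot k_j,
\]
in such a way that $|k_j\pm k_{j'}|\ge\lambda_j/C$ whenever $j\ne j'$ and
$B_j\cap B_{j'}\ne\emptyset$. This is possible because, for $n\ge2$, a sphere
cannot be covered by $2m$ balls of much smaller radius. Put
\[
\psi=\Pi\sum_j\chi_j(x)e^{i(\tau_jt+k_j\cdot x)},\qquad
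\varphi=e^{-\ell}\psi,\qquad P'=-a\pa_t-\Delta .
\]
Then $|\psi|\le1$, and $\varphi$ vanishes to infinite order on $\pa B$. Our
choice gives
\[
-ia\tau_j+|k_j|^2+2ig_j\cdot k_j-|g_j|^2=K^{3/2}.
\]
Also $|\nabla\ell-g_j|\le C/\rho$ on $B_j$ and $|k_j|\le2\lambda_j$. Hence
\begin{equation}\label{quasi}
|P'\varphi-K^{3/2}\varphi|\le C_1\lambda\rho^{-1}e^{-\ell}.
\end{equation}

\step2 For $(t,x)\in\R\times B$, let $D$ be the parabolic cylinder with center
$(t,x)$ and radius $1/\lambda(x)$, and let $D^*$ have twice this radius. By
\eqref{scales}, on $D^*$ the functions $\lambda$, $\rho$ and $e^{-\ell}$ are
comparable to their values at the center. Freeze the $\chi_j$ at $x$, which
changes $\psi$ on $D$ by $O(K^{-1/4})$, and rescale $D$ to unit size. We
obtain a sum of at most $2m$ exponentials whose frequencies are uniformly
bounded and uniformly separated, and whose coefficients have moduli adding up
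to $1$. Such sums form a compact family of non-zero analytic functions.
Therefore, for each $\delta>0$ there is $\sigma\in(0,1)$ such that, for all
large $K$, the set
\[
\cN=\{(t,x)\in\R\times B:\ |\psi|\le\sigma\}
\]
satisfies $|\cN\cap D|\le\delta|D|$ for every $D$. The number $\delta$ will be
chosen in Step 3, independently of $K$, $T$ and $y$. We then fix $K$ so large
that, in addition,
\[
V:=\sigma K^{3/2}+C_1\lambda/\rho\le2\sigma\lambda^2 .
\]
Let $\cN'=(\R\times B)\setminus\cN$. Define $c=\overline\psi/|\psi|$ on $\cN'$
and $c=0$ elsewhere. After translating $\psi$ in time, we may assume that the
open set $\cN'$ meets $\{t=0\}$.

\step3 Let $y_0=Ac(0,\cdot)/a$ with $A>0$. Suppose that a solution of
\eqref{sysc} satisfies $y(T)=0$, and extend it by zero for $t\notin[0,T]$.
Near $\R\times\overline B$, the distribution $Py$ is the finite measure
$\mathfrak m=cf_p(y)+Ac(0,\cdot)\delta_{t=0}$. Thus
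\begin{equation}\label{I}
I:=\int yP'\varphi=\int\varphi\,d\mathfrak m
=\int|\varphi|\,d|\mathfrak m|\ge\sigma\int e^{-\ell}\,d|\mathfrak m| .
\end{equation}
The fundamental solution of $P$ is locally in $L^{1+1/n}$. In $D^*$, write $y$
as its convolution with $\one_{D^*}\mathfrak m$ plus a solution of the
homogeneous equation. Scaling and H\"older's inequality give
\[
\int_{D\cap\cN}|y|\le C\delta^{1/(n+1)}
\Big(\int_{D^*}|y|+\lambda(x)^{-2}|\mathfrak m|(D^*)\Big).
\]
Multiply by the value of $Ve^{-\ell}$ at the center, and sum over a covering
of $\R\times B$ by cylinders $D$ for which the $D^*$ have bounded overlap. Let
$J$ and $J'$ be the integrals of $Ve^{-\ell}|y|$ over $\cN$ and $\cN'$; both
are finite. Using $V\le2\sigma\lambda^2$ and \eqref{I}, we find
\[
J\le C\delta^{1/(n+1)}(J+J'+I),
\]
with $C$ independent of $\delta,\sigma,K$. Choose $\delta$ so that
$C\delta^{1/(n+1)}\le1/4$. Then $J\le(J'+I)/3$. On the other hand,
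\eqref{quasi} gives $I\le J+J'/\sigma$. Hence $I\le2J'/\sigma$, and so
\begin{equation}\label{I2}
I\le\int_{\cN'}V_1|\varphi||y|,\qquad
V_1=2\sigma^{-2}V\le C_{K,\sigma}\,d^{-3N/2-2}.
\end{equation}

\step4 According as $\ln^p(1+|y|)\ge2V_1$ or not, we see that
\[
V_1|y|\le\tfrac12f_p(y)+V_1\exp\big((2V_1)^{1/p}\big).
\]
Inserting this in \eqref{I2} for $0<t<T$ and using \eqref{I}, we obtain
\[
A\int_B|c(0,x)\varphi(0,x)|\,dx\le I\le
2T\int_BV_1\exp\big((2V_1)^{1/p}-\ell\big)\,dx .
\]
The first integral is positive, and the last is finite because $3N/2+2<pN$.
This is impossible for large $A$.

If $p>2$, take instead $c=\psi=1$, $K=1$, $\cN=\emptyset$, and $N$ with
$2N+2<pN$. The equalities in \eqref{I} then give
$I\le\int V_1|\varphi||y|$ directly, with $V_1=Cd^{-2N-2}$, and Step 4 applies
again.
\end{proof}

\end{document}
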